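\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}

\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newenvironment{proof}
{\noindent {\em Proof.}}
{\hfill $\Box$}

\numberwithin{pro}{section}
\numberwithin{lem}{section}
\numberwithin{cor}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\begin{document}
\title{Homotopy Rigidity of Maps between Spheres up to the Doubling of Area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The mean curvature flow deforms every area-decreasing map between unit spheres to a constant map. This article studies maps that are allowed to increase area. We show that a self-map of an even-dimensional sphere that stretches areas by a factor less than $2$ is homotopic to a constant map or to an isometry. In every dimension, a fiberwise map of nonzero degree between sphere bundles that satisfies the same bound preserves the rational Pontryagin classes, provided the Euler class vanishes. The constant $2$ is optimal in both statements.
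\end{abstract}

\section{Introduction}
A bound on the first derivative of a map can force it into a canonical homotopy class. Let $\lambda_1,\lambda_2,\cdots$ be the singular values of the differential of a map $f$ between unit spheres. Wang \cite{wa} proved that the mean curvature flow of the graph of $f$ converges to the graph of a constant map when $\prod(1+\lambda_i^2)<2$, and raised the question of the optimal hypothesis. Tsui and Wang \cite{tw} reached the same conclusion for area-decreasing maps, that is, when $\lambda_i\lambda_j<1$ for all $i\neq j$. Their theorem was extended to other manifolds in \cite{ll}, \cite{ss}, \cite{ttw}, and the borderline case $\lambda_i\lambda_j\leq 1$ was treated in \cite{ltw}.

For self-maps of $S^n$ these results stop at $\lambda_i\lambda_j=1$, the value taken by the identity. Beyond that value one should ask for how long the constants and the isometries remain the only models. Comparing volumes excludes a map of degree two only while $\lambda_i\lambda_j<2^{2/n}$, a bound which tends to $1$ as $n$ grows. We find the exact threshold in every even dimension.

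\vskip 10pt \noindent {\bf Theorem A.} {\it Let $n$ be even and let $f:S^n\to S^n$ be a smooth map. If $\lambda_i\lambda_j<2$ everywhere for all $i\neq j$, then $f$ is homotopic to a constant map or to an isometry. The conclusion still holds if one only assumes that the restriction of $f$ to each great two-sphere has area less than $8\pi$.} \vskip 10pt

Areas of maps are always counted with multiplicity. The second theorem concerns families of maps and applies in all dimensions. We write $S(V)$ for the unit sphere bundle of a Euclidean vector bundle $V$. A {\it fiberwise map} covers the identity of the base, is smooth on each fiber, and depends continuously on the base point in the $C^\infty$ topology.

\vskip 10pt \noindent {\bf Theorem B.} {\it Let $V$ and $V'$ be oriented Euclidean vector bundles of rank $n+1\geq 3$ over a finite connected complex $Z$. Let $f:S(V)\to S(V')$ be a fiberwise map of degree $d$ with $\lambda_i\lambda_j<2$ on every fiber for all $i\neq j$. Take cohomology with coefficients in a field in which $2d\neq0$. If $n$ is even, or if the Euler class of $V$ vanishes, then $V$ and $V'$ have the same Pontryagin classes.} \vskip 10pt

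In neither theorem can $2$ be replaced by a larger number, for any $n$. The examples are given at the end of \S 4.

One motivation of \cite{wa} was Smale's theorem that the diffeomorphism group of $S^2$ retracts to $O(3)$. Theorem B shows that the area bound alone retains all of the rational homotopy of the rotation group, even though the maps need not be injective.

\begin{cor}\label{smale}
Let $n\geq2$ and let $\mathcal M$ be the space of smooth maps $S^n\to S^n$ with $\lambda_i\lambda_j<2$ for all $i\neq j$. The inclusion $SO(n+1)\to\mathcal M$ is injective on $\pi_l\otimes\Q$ for every $l\geq1$.
\end{cor}

The rational homotopy of $SO(n+1)$ has total dimension $\lfloor (n+1)/2\rfloor$, while that of the space of all maps of degree one has dimension one. So nearly all of it is lost once the bound is removed. Theorem B also restricts single maps between odd-dimensional manifolds of constant curvature.

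\begin{cor}\label{forms}
Let $f:\Sigma_1\to\Sigma_2$ be a smooth homotopy equivalence between closed manifolds of constant curvature $1$ and odd dimension $n\geq3$. If $\lambda_i\lambda_j<2$ for all $i\neq j$, then $f$ preserves the Pontryagin classes modulo every odd prime.
\end{cor}

For instance, the lens spaces $L(7;1,1,1)$ and $L(7;1,2,4)$ are homotopy equivalent, but $p_1$ vanishes only for the second. Every smooth homotopy equivalence between them therefore stretches some area element by a factor of at least $2$.

The classical counterpart of Theorem A says that a self-map of $S^n$ with Lipschitz constant less than $2$ has degree $0$ or $\pm1$, see \cite{ol} and \cite[Chapter 2]{gr2}. Its proof compares distances between points. That is not possible here, because a bound on $\lambda_i\lambda_j$ gives no modulus of continuity.

We do not move the graph of $f$ as a whole. We restrict $f$ to two-spheres and uniformize the induced metrics. This step is due to Gromov \cite[p.~179]{gr1}, who used it for maps of very small area distortion; see the account in \cite{gu}, and also \cite{cm}. We then run the harmonic heat flow on all the two-spheres at once and recenter them at regular times in the manner of Hersch \cite{he}. Below energy $8\pi$ the recentering prevents bubbling, and each sphere approaches a point or a great sphere. A cup product argument of Lusternik--Schnirelmann type turns this alternative into relations among characteristic classes, one of which reads $d^3=d$. Related arguments with great circles are familiar from the theory of closed geodesics \cite{btz}.

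The cubic relation comes from an Euler class of degree $n-2$, and this is why $n$ is even in Theorem A. We do not know whether Theorem A holds for odd $n$, and we prove nothing new about maps $S^m\to S^n$ with $m>n$. The deformation of two-spheres is constructed in \S 3. The theorems and corollaries are proved in \S 4.

\section{Preliminaries}

Let $S$ be a surface diffeomorphic to $S^2$. A metric on $S$ is {\it round} if it has curvature $1$. A round metric identifies $S$ with the unit sphere of $\R^3$, uniquely up to $O(3)$. For a smooth map $\phi:S\to S^n\subset\R^{n+1}$ we write
\[
d\mu_\phi=\frac12|d\phi|^2\,dA,\qquad E(\phi)=\mu_\phi(S).
\]
The measure $\mu_\phi$ depends on the metric of $S$ only through its conformal class.

A nonconstant harmonic map $S^2\to S^n$ is a branched minimal immersion, and its energy equals its area. By the theorem of Calabi \cite{ca}, see also Barbosa \cite{ba}, the smallest great sphere containing its image has even dimension $2l$, and the area is at least $2\pi l(l+1)$. When $l=1$ the map is a branched conformal covering. This gives the following gap.

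\begin{lem}\label{gap}
A nonconstant harmonic map $S^2\to S^n$ has energy at least $4\pi$. If its energy is less than $8\pi$, it is a conformal diffeomorphism onto a great two-sphere and its energy is $4\pi$.
\end{lem}

We need four facts about the harmonic heat flow $\phi_t$ from the round $S^2$ to $S^n$. They are due to Struwe \cite{st}; for (d) see also \cite{dt}. The number $4\pi$ in them comes from Lemma \ref{gap}.

\begin{itemize}
\item[(a)] A smooth initial map has a unique smooth solution on a maximal interval $[0,T)$, and the solution depends continuously on the initial map. It satisfies
\[
E(\phi_0)-E(\phi_t)=\int_0^t\!\!\int|\partial_s\phi_s|^2\,dA\,ds
\]
and, for $r\leq 1/2$ and an absolute constant $C_0$,
\[
\mu_{\phi_t}(B_r(x))\leq\mu_{\phi_0}(B_{2r}(x))+C_0\,r^{-2}\,t\,E(\phi_0).
\]
\item[(b)] If $T<\infty$, a nonconstant harmonic sphere splits off at some point $x$. Thus $\limsup_{t\to T}\mu_{\phi_t}(B_r(x))\geq4\pi$ for every $r>0$.
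\item[(c)] There is $\epsilon_0>0$ such that, if $\mu_{\phi_t}(B_\rho(x))\leq\epsilon_0$ for all $x$ and all $t\in[0,\tau]$, then $\sup|d\phi_\tau|$ is bounded in terms of $n$, $\rho$, $\tau$ and an upper bound for $E(\phi_0)$.
\item[(d)] Suppose a sequence of smooth maps has bounded energy and tension fields tending to zero in $L^2$. Then a subsequence converges weakly in $W^{1,2}$ to a smooth harmonic map. The convergence is strong unless a nonconstant harmonic sphere splits off. In particular it is strong if, for some $r,\eta>0$, each map has energy at most $4\pi-\eta$ in every ball of radius $r$.
\end{itemize}

A measure $\mu$ on $S$ is {\it balanced} for a round metric if $\int x\,d\mu(x)=0$ in $\R^3$.

\begin{lem}\label{center}
Given a conformal structure on $S$ and a nonzero measure $\mu$ with smooth density, there is exactly one round metric in the conformal class for which $\mu$ is balanced. It depends continuously on these data in the $C^\infty$ topology.
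\end{lem}

Existence is Hersch's lemma \cite{he}. Uniqueness and continuity in $\mu$ are the properties of the conformal barycenter of Douady and Earle \cite{de}. Continuity in the conformal structure follows from the continuous dependence of the uniformizing map \cite{ab}, \cite{es}.

A balanced measure cannot be concentrated. If $p\in S$ and $\rho<\pi/2$, then
\[
0=\int\langle x,p\rangle\,d\mu\geq\mu(B_\rho(p))\cos\rho-\bigl(\mu(S)-\mu(B_\rho(p))\bigr),
\]
and hence
\begin{equation}\label{half}
\mu(B_\rho(p))\leq\frac{\mu(S)}{1+\cos\rho}.
\end{equation}

Cohomology is taken with coefficients in a field of characteristic different from $2$. The Euler class $e$ of an oriented bundle of odd rank then vanishes, the total Pontryagin class $p$ is multiplicative, and $e^2=p_l$ for an oriented bundle of rank $2l$. See \cite{ms}.

\section{Deformation of families of two-spheres}
In this section $Y$ is a compact metric space, and $P$ and $V'$ are oriented Euclidean vector bundles over $Y$ of ranks $3$ and $n+1$. We consider a fiberwise map $\phi:S(P)\to S(V')$ whose area on every fiber is less than $8\pi$. All homotopies preserve the fibers.

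\begin{pro}\label{cover}
The space $Y$ is the union of two open sets $A$ and $B$ with the following properties. Over $A$, the map $\phi$ is homotopic to a map that is constant on each fiber. Over $B$, it is homotopic to a fiberwise diffeomorphism onto $S(P')$, where $P'$ is a subbundle of $V'|_B$ of rank three.
\end{pro}

We first study a single sphere. Fix a number $c<8\pi$. A pair $(g,\phi)$, consisting of a round metric on $S$ and a smooth map $S\to S^n$, is called {\it admissible} if $E(\phi)\leq c$ and either $E(\phi)<2\pi$ or $\mu_\phi$ is balanced for $g$.

\begin{lem}\label{time}
There are $r,\eta,\tau>0$, depending only on $c$, such that the heat flow of every admissible pair is smooth on $[0,\tau]$ and satisfies
\begin{equation}\label{spread}
\mu_{\phi_t}(B_r(x))\leq4\pi-\eta\qquad\text{for all }x\in S,\ t\in[0,\tau].
\end{equation}
\end{lem}

\begin{proof}
Since $c<8\pi$, we can choose $r\leq1/2$ and $\eta\leq\pi$ with $c/(1+\cos2r)\leq4\pi-2\eta$. By (\ref{half}), an admissible pair has energy at most $4\pi-2\eta$ in every ball of radius $2r$. Choose $\tau$ with $C_0r^{-2}\tau c\leq\eta$. By (a), inequality (\ref{spread}) holds for $t\leq\tau$ as long as the flow exists. By (b), the maximal time is greater than $\tau$.
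\end{proof}

\vskip 10pt
Given a round metric, let $\phi^{(0)}$ and $\phi^{(1)}$ be the $L^2$ projections of the $\R^{n+1}$-valued function $\phi$ to the spherical harmonics of degree $0$ and $1$. Thus $\phi^{(0)}$ is a constant vector, and $\phi^{(1)}$ is the restriction of a linear map $\R^3\to\R^{n+1}$.

\begin{lem}\label{slow}
For every $\theta>0$ there is $\delta(\theta)>0$ with the following property. If $(g,\phi)$ is admissible and $E(\phi)-E(\phi_\tau)<\delta(\theta)$, then one of the following holds, the projections being taken with respect to $g$:
\begin{itemize}
\item[(i)] $E(\phi_\tau)<\theta$ and $\sup|\phi_\tau-\phi_\tau^{(0)}|<1$;
\item[(ii)] $|E(\phi_\tau)-4\pi|<\theta$ and $\sup|\phi_\tau-\phi_\tau^{(1)}|<1$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose not. Then there are admissible maps $\phi^i$ on the standard sphere whose energy losses $\delta_i=E(\phi^i)-E(\phi^i_\tau)$ tend to zero and for which both (i) and (ii) fail. By (a), there are times $t_i\in[0,\tau]$ at which the tension fields tend to zero in $L^2$. By (d) and (\ref{spread}), after passing to a subsequence, $\phi^i_{t_i}$ converges strongly in $W^{1,2}$ to a harmonic map $h$ with $E(h)\leq c$.

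For every $t\in[0,\tau]$ we have
\[
\|\phi^i_t-\phi^i_{t_i}\|_{L^2}^2\leq\tau\delta_i,\qquad |E(\phi^i_t)-E(\phi^i_{t_i})|\leq\delta_i.
\]
Regarding the maps as $\R^{n+1}$-valued and integrating by parts gives
\[
\int|d\phi^i_t-dh|^2=2E(\phi^i_t)-2E(h)+2\int\langle\phi^i_t-h,\Delta h\rangle.
\]
It follows that $\phi^i_t\to h$ in $W^{1,2}$, uniformly in $t\in[0,\tau]$. So the hypothesis of (c) holds with a fixed radius for all large $i$. The maps $\phi^i_\tau$ then have bounded gradient and converge uniformly to $h$.

If $h$ is constant, (i) holds for large $i$. Otherwise, by Lemma \ref{gap}, $h$ is a conformal diffeomorphism onto a great two-sphere and $E(h)=4\pi$. For large $i$ we then have $E(\phi^i)>2\pi$, so $\mu_{\phi^i}$ is balanced. Since $\phi^i\to h$ in $W^{1,2}$, the measure $\mu_h$ is balanced for the standard metric. It is also balanced for the round metric induced by $h$, because it is the area measure of that metric. By the uniqueness in Lemma \ref{center}, the two metrics agree. Hence $h$ is the restriction of a linear isometry, $h=h^{(1)}$, and (ii) holds for large $i$. Both cases contradict the choice of $\phi^i$.
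\end{proof}

\vskip 10pt
\noindent{\em Proof of Proposition \ref{cover}.}
Let $\bar g$ be the given metric on the fibers of $S(P)$, and let $\phi^*h_0$ be the pullback of the metric on the fibers of $S(V')$. By compactness, there are $\epsilon>0$ and $c<8\pi$ such that
\[
\hat g=\phi^*h_0+\epsilon\bar g
\]
has area at most $c$ on every fiber. Since $\phi^*h_0\leq\hat g$, the energy of $\phi$ in the conformal structure of $\hat g$ is at most $c$. We keep these conformal structures from now on. Applying Lemma \ref{center} to the area measure of $\hat g$ gives a continuous family of round metrics in them.

For a round metric $g$ and a map $\psi$, let $R(g,\psi)$ be the round metric conformal to $g$ that balances
\[
\mu_\psi+\max\{0,\,2\pi-E(\psi)\}\,dA_g.
\]
This measure is never zero, so $R$ is defined and continuous. If $E(\psi)\leq c$, the pair $(R(g,\psi),\psi)$ is admissible.

Apply $R$ once to obtain a family of admissible pairs $(g_0,\psi_0)$ with $\psi_0=\phi$. For $j\geq1$, step $j$ consists of flowing $\psi_{j-1}$ for time $\tau$ in the metric $g_{j-1}$, calling the result $\psi_j$, and setting $g_j=R(g_{j-1},\psi_j)$. These operations are continuous, and they commute with diffeomorphisms of the domain and isometries of the target. They are therefore well defined on the whole bundle. Each $\psi_j$ is a fiberwise map homotopic to $\phi$. The energies $E_j=E(\psi_j)$ are continuous functions on $Y$, and $E_j\leq E_{j-1}$.

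Let $\delta_1=\min\{1,\delta(1)\}$ and $\theta=\delta_1/4$, and fix an integer $N>c/\delta(\theta)$. On each fiber, any $N$ consecutive steps include one that loses less than $\delta(\theta)$ of energy. After such a step the energy is less than $\theta$ or within $\theta$ of $4\pi$. In particular $E_N<4\pi+\theta$ on all of $Y$. Define
\[
A=\{E_{N+1}<4\pi-\theta\},\qquad B=\{E_{N+1}>4\pi-2\theta\}.
\]
These sets are open and cover $Y$.

On $A$, one of the steps $N+2,\cdots,2N+1$ loses less than $\delta(\theta)$. The energy is already below $4\pi-\theta$, so alternative (i) occurs and $E_{2N+1}<\theta$. Step $2N+2$ then loses less than $\delta_1$, and Lemma \ref{slow} gives $|\psi-\psi^{(0)}|<1$ for $\psi=\psi_{2N+2}$. Since $|\psi|=1$, the segment from $\psi$ to $\psi^{(0)}$ avoids the origin. Its radial projection is a homotopy to a fiberwise constant map.

On $B$, step $N+1$ loses less than $3\theta<\delta_1$, and $E_{N+1}>1$. Lemma \ref{slow} gives $|\psi-\psi^{(1)}|<1$ for $\psi=\psi_{N+1}$. As before, $\psi$ is homotopic to $\psi^{(1)}/|\psi^{(1)}|$. On each fiber, $\psi^{(1)}$ is a linear map of $\R^3$ with no zero on the unit sphere, so it is injective. The images form a subbundle $P'$ of rank three, and $\psi^{(1)}/|\psi^{(1)}|$ is a fiberwise diffeomorphism onto $S(P')$.
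\hfill $\Box$

\vskip 10pt
We now express the proposition in cohomology. Extend $\phi$ to a fiber-preserving map of pairs
\[
\hat\phi:(D(P),S(P))\to(V',V'\setminus0),
\]
where $D(P)$ is the unit disk bundle. The extension is unique up to homotopy. If $U_{V'}$ and $U_P$ denote the Thom classes, the equation
\[
\hat\phi^*U_{V'}=U_P\smile u(\phi)
\]
defines a class $u(\phi)\in H^{n-2}(Y)$. It depends only on the homotopy class of $\phi$, and it is compatible with restriction to subsets of $Y$. Put
\[
k=\lfloor n/2\rfloor,\qquad R_j(V')=\sum_{i=0}^j p_i(V')\,(-p_1(P))^{j-i}\in H^{4j}(Y).
\]

\begin{pro}\label{relation}
The class $u=u(\phi)$ satisfies
\begin{equation}\label{linear}
u\,R_k(V')=0.
\end{equation}
If $n$ is even, it also satisfies
\begin{equation}\label{cubic}
u^3=u\,R_{k-1}(V').
\end{equation}
\end{pro}

\begin{proof}
A fiberwise constant map has an extension that avoids the zero section. Hence $u|_A=0$.

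Over $B$, orient $P'$ so that the diffeomorphism $S(P)\to S(P')$ preserves orientation. Its radial extension pulls $U_{P'}$ back to $U_P$. The restriction of $U_{V'}$ to $P'$ is $U_{P'}\smile e(P'^\perp)$. Therefore
\[
u|_B=e(P'^\perp).
\]
The pullback of $P$ to $S(P)$ is the vertical tangent bundle plus a trivial line, and the same is true of $P'$. So $p_1(P)$ and $p_1(P')$ have the same pullback to $S(P)|_B$. This pullback is injective by the Gysin sequence, since $e(P)=0$. Thus $p_1(P')=p_1(P)$ on $B$, and the Whitney formula gives
\[
p_j(P'^\perp)=R_j(V')|_B.
\]
The bundle $P'^\perp$ has rank $n-2<2k$, so $R_k(V')$ vanishes on $B$. If $n$ is even, the rank is $2(k-1)$, so $u^2-R_{k-1}(V')$ vanishes on $B$ as well.

A class vanishing on $A$ lifts to $H^*(Y,A)$, and a class vanishing on $B$ lifts to $H^*(Y,B)$. Their product comes from $H^*(Y,A\cup B)=0$. This proves both relations.
\end{proof}

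\section{Degree and Pontryagin classes}
In this section we apply Proposition \ref{relation} to the restrictions of $f$ to round two-spheres. We begin with the space that parametrizes the great ones.

Let $V$ be an oriented Euclidean bundle of rank $n+1\geq3$ over a finite complex $Z$. Let $Q\to Z$ be the bundle of oriented two-planes $L\subset V$, and let $x=e(L)\in H^2(Q)$. The fiber of $Q$ is a smooth complex quadric of complex dimension $n-1$, on which $x$ is the hyperplane class up to sign. Its cohomology has dimension $n$ for even $n$ and dimension $n+1$ for odd $n$, and $x^{n-1}\neq0$ on it.

Let $F=S(L^\perp)\to Q$. A point of $F$ is a plane $L$ together with a unit normal vector $\nu$. Over $F$ we have the oriented bundle
\[
P=L\oplus\R\nu\subset V,\qquad p_1(P)=x^2.
\]

\begin{lem}\label{free}
If $n$ is even, or if $e(V)=0$, then $1,x,\cdots,x^{n-2}$ are linearly independent over $H^*(Z)$ in $H^*(F)$.
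\end{lem}

\begin{proof}
By the Gysin sequence, the kernel of $H^*(Q)\to H^*(F)$ is the ideal generated by $y=e(L^\perp)$.

If $n$ is even, $L^\perp$ has odd rank and $y=0$. The classes $1,x,\cdots,x^{n-1}$ restrict to a basis on the fiber of $Q$, so they form a basis of $H^*(Q)$ over $H^*(Z)$ by the Leray--Hirsch theorem.

If $n$ is odd, then
\[
xy=e(V)=0,\qquad y^2=p_{(n-1)/2}(L^\perp)=\pm x^{n-1}+\cdots,
\]
where the dots stand for lower powers of $x$ with coefficients in $H^*(Z)$. On the fiber, $y$ is nonzero because $y^2\neq0$. It is not a multiple of $x^{(n-1)/2}$, because $xy=0$ and $x^{(n+1)/2}\neq0$. So $1,x,\cdots,x^{n-1},y$ form a basis of $H^*(Q)$ over $H^*(Z)$. Since $xy=0$, the kernel consists of the classes $ay+by^2$ with $a,b\in H^*(Z)$. If such a class is a combination of $1,\cdots,x^{n-2}$, its coefficients of $y$ and $x^{n-1}$ show that $a=b=0$.
\end{proof}

\vskip 10pt
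We shall also use the following observation. If $f:S(V)\to S(V')$ has degree $d$ on the fibers, its radial extension pulls $U_{V'}$ back to $d\,U_V$. Consequently
\begin{equation}\label{degree}
e(V')=d\,e(V),\qquad u(f\circ\iota)=d\,u(\iota)
\end{equation}
for every family $\iota$ of two-spheres in $S(V)$.

\vskip 10pt \noindent {\bf Theorem A.} {\it Let $n$ be even and let $f:S^n\to S^n$ be a smooth map whose restriction to each great two-sphere has area less than $8\pi$. Then $f$ is homotopic to a constant map or to an isometry. This applies in particular if $\lambda_i\lambda_j<2$ everywhere for all $i\neq j$.} \vskip 10pt

\begin{proof}
The last sentence is clear, since a great two-sphere has area $4\pi$. By Hopf's theorem, it is enough to show that the degree $d$ of $f$ is $0$ or $\pm1$. For $n=2$ this holds because the area of $f$ is at least $4\pi|d|$. Assume $n\geq4$ and use rational coefficients.

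Take $Z$ to be a point, $V=V'=\R^{n+1}$ and $Y=F$. Let $\iota:S(P)\to S^n$ be the inclusion and $\phi=f\circ\iota$. We have $u(\iota)=e$, where $e=e(P^\perp)$. By (\ref{degree}), $u(\phi)=de$. The bundle $P^\perp$ has rank $2(k-1)$, so
\[
e^2=p_{k-1}(P^\perp)=(-x^2)^{k-1}=R_{k-1}(V').
\]
Relation (\ref{cubic}) becomes
\[
(d^3-d)\,e\,x^{n-2}=0\quad\text{in }H^*(F).
\]
Now $P^\perp$ is the vertical tangent bundle of $F\to Q$, and the fiber is the even-dimensional sphere $S^{n-2}$. The integral of $e$ over the fiber is therefore $\pm2$. Integrating the last equation gives $2(d^3-d)x^{n-2}=0$ in $H^*(Q)$. Since $x^{n-2}\neq0$, we conclude that $d^3=d$.
\end{proof}

\vskip 10pt \noindent {\bf Theorem B.} {\it Let $f:S(V)\to S(V')$ be a fiberwise map of degree $d$ with $\lambda_i\lambda_j<2$ on every fiber for all $i\neq j$. Take coefficients in a field in which $2d\neq0$. If $n$ is even, or if $e(V)=0$, then $p_i(V)=p_i(V')$ for all $i$.} \vskip 10pt

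\begin{proof}
This time we use all round two-spheres. Let $Y=S(P^\perp\oplus\R)$, an oriented $S^{n-2}$-bundle over $F$. Write its points as $(w,r)$ with $w\in P^\perp$ and $|w|^2+r^2=1$. Over $Y$, define
\[
\iota:S(P)\to S(V),\qquad\iota(s)=w+rs.
\]
On each fiber $\iota$ has area $4\pi r^2\leq4\pi$, so $f\circ\iota$ has area less than $8\pi$.

We claim that the integral of $u(\iota)$ over a fiber of $Y\to F$ is $\pm2$. Up to sign, this integral is the degree of
\[
S^{n-2}\times(D^3,S^2)\to(\R^{n+1},\R^{n+1}\setminus0),\qquad((w,r),s)\mapsto w+rs.
\]
There are two zeros, at $w=0$, $s=0$, $r=\pm1$, and both are nondegenerate. The coordinate $w$ induces opposite orientations of $S^{n-2}$ at the two poles, and $s\mapsto-s$ reverses the orientation of $D^3$. The two zeros thus have the same sign, which proves the claim.

Apply (\ref{linear}) to $\iota$ and to $f\circ\iota$. In view of (\ref{degree}),
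\[
u(\iota)\,R_k(V)=0,\qquad d\,u(\iota)\,R_k(V')=0.
\]
The classes $R_k(V)$ and $R_k(V')$ are pulled back from $F$. Integrating over the fiber of $Y\to F$ and using $2d\neq0$, we find that both vanish in $H^*(F)$. Their difference is
\[
\sum_{i=1}^k\bigl(p_i(V')-p_i(V)\bigr)(-x^2)^{k-i}=0.
\]
Only powers of $x$ of exponent at most $2k-2\leq n-2$ occur. By Lemma \ref{free}, $p_i(V')=p_i(V)$ for $i\leq k$.

For even $n$ there are no further Pontryagin classes. For odd $n$ the only remaining one is the square of the Euler class. It vanishes for $V$ by assumption and for $V'$ by (\ref{degree}).
\end{proof}

\vskip 10pt
\noindent{\em Proof of Corollary \ref{smale}.}
Suppose $\alpha:S^l\to SO(n+1)$ extends to a map $D^{l+1}\to\mathcal M$. We must show that $\alpha$ has finite order. Let $V$ be the bundle over $S^{l+1}$ with clutching function $\alpha$, and let $V'$ be trivial. Use the extension of $\alpha$ over one hemisphere and the identity over the other. This defines a fiberwise map $S(V)\to S(V')$ of degree one with $\lambda_i\lambda_j<2$. By (\ref{degree}), $e(V)=0$. By Theorem B, the rational Pontryagin classes of $V$ vanish. The ring $H^*(BSO(n+1);\Q)$ is a polynomial algebra generated by Pontryagin and Euler classes, so these classes detect $\pi_{l+1}(BSO(n+1))\otimes\Q$. Hence $\alpha$ has finite order.
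\hfill $\Box$

\vskip 10pt
\noindent{\em Proof of Corollary \ref{forms}.}
Write $\Sigma_i=S^n/\Gamma_i$. Since $n$ is odd, $\Gamma_i\subset SO(n+1)$. The flat bundle $V_i=(S^n\times\R^{n+1})/\Gamma_i$ is isomorphic to $T\Sigma_i\oplus\R$, so its Euler class vanishes. The lift $\tilde f:S^n\to S^n$ has degree $\pm1$ and is equivariant with respect to $f_*:\Gamma_1\to\Gamma_2$. The formula $(y,v)\mapsto(y,\tilde f(v))$ therefore defines a fiberwise map $S(V_1)\to S(f^*V_2)$ with $\lambda_i\lambda_j<2$. Apply Theorem B with coefficients in $\Z/p$, where $p$ is an odd prime.
\hfill $\Box$

\vskip 10pt
It remains to show that the constant $2$ is optimal. Let $n\geq2$ and $0<\epsilon<1$. Choose $t_0\in(0,\pi/2)$ with $1/\cos t_0\leq1+\epsilon$. Choose a smooth function $\beta$ on $[0,\pi/2]$ that vanishes near $0$, equals $t$ for $t\geq t_0$, and satisfies $0\leq\beta(t)\leq t$ and $0\leq\beta'\leq1+\epsilon$. On $S^n\subset\C\oplus\R^{n-1}$ define
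\[
f(z\sin t,\,w\cos t)=(z^2\sin\beta(t),\,w\cos\beta(t)),\qquad|z|=|w|=1.
\]
This map is smooth and has degree two. Its singular values are
\[
\frac{2\sin\beta}{\sin t}\leq2,\qquad\beta'\leq1+\epsilon,\qquad\frac{\cos\beta}{\cos t}\leq1+\epsilon,
\]
the last with multiplicity $n-2$. So $\lambda_i\lambda_j\leq2(1+\epsilon)$ for $i\neq j$, and Theorem A fails for any constant larger than $2$.

The map $f$ also intertwines the rotation of $\C$ by an angle with the rotation by twice that angle. If $H$ is the Hopf line bundle over $\C P^2$, we obtain a fiberwise map
\[
S(H\oplus\R^{n-1})\to S(H^{\otimes2}\oplus\R^{n-1})
\]
with the same singular values. Both Euler classes vanish, but the first Pontryagin classes are $c_1(H)^2$ and $4c_1(H)^2$. Hence Theorem B also fails for any constant larger than $2$, in every dimension.

\end{document}
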